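\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{remark}[proposition]{Remark}
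\numberwithin{equation}{section}

\begin{document}

\title[Stochastic Burgers with Very Smooth Forcing]{The Structure of the Stochastic Burgers Equation with Very Smooth Forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the law at a fixed time of the stochastic Burgers equation when the spectrum of the noise may decay faster than any power. The null sets of this law depend on the width of the strip in which the noise is analytic. For regular spectra of width zero, the law is equivalent to the Gaussian law of the linear equation. For regular spectra of finite positive width, it is equivalent to the law of that Gaussian field plus a random finite number of complex poles. For infinite width, the solution is meromorphic with infinitely many poles, and its law is singular with respect to every Gaussian measure and every finite chaos expansion. Nevertheless, for any analytic noise, the transition probabilities from all initial conditions and at all times are mutually equivalent exactly when the forced frequencies generate the integers. This answers, for the Burgers equation, a question of Mattingly, Romito and Su.
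\end{abstract}
\maketitle

\section{Introduction}

At the level of null sets, a diffusion in $\R^n$ hardly distinguishes ellipticity from hypoellipticity. Whether the noise acts in every direction or is spread by the drift, the transition probabilities have Lebesgue densities. For a stochastic PDE, the existence of densities splits into two questions. Do the transition probabilities share their null sets? If they do, are these the null sets of the Gaussian law of the linear equation?

Much is known when the forcing has a power law spectrum. After the early works \cite{DD04,MS05}, Mattingly, Romito and Su \cite{MRS} proved that the law of the Burgers equation is absolutely continuous with respect to the Gaussian law when the noise operator satisfies $Q\approx A^{\alpha/2}$, where $A=-\partial_{xx}$ and $\alpha<1$. Coe, Hairer and Tolomeo \cite{CHT} proved equivalence for the two-dimensional Navier--Stokes equations, and Gu and Komorowski \cite{GK} proved absolute continuity for a perturbed KPZ equation. Hairer, Kusuoka and Nagoji \cite{HKN} showed that, for many equations, the Gaussian description fails when the noise is too rough.

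Here we are concerned with noise that is too smooth. The hypoelliptic theory of \cite{MP,HM06,HM11} provides densities for finite-dimensional projections and an asymptotic form of the strong Feller property, but does not describe the null sets of the full law. Recently, Liu and Xiang \cite{LX} used controllability to study the strong Feller property for a heat equation driven by a single Brownian motion. The paper \cite{MRS} ends by asking for the structure of the transition measure when $Q\approx e^{-A}$, and predicts a resemblance to finite-dimensional hypoelliptic systems.

We answer this question for the Burgers equation and locate the smooth end of the Gaussian regime. The first question above has a positive answer for every analytic noise satisfying the natural bracket condition. The answer to the second changes exactly when the noise becomes analytic. From that point on, the small scales can be governed by poles of the solution in the complex plane, and these poles move randomly. That complex singularities make the dissipation range non-Gaussian was predicted by Frisch and Morf \cite{FM}, following Kraichnan \cite{Kra}.

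\vspace{1em}
\noindent\textbf{Outline of Paper: }
Section~\ref{sec:main} states the results and Section~\ref{sec:ideas} explains the arguments. Section~\ref{sec:prelim} collects estimates on the Cole--Hopf transform. In Section~\ref{sec:equiv} we prove that the transition probabilities are equivalent. This is used in Section~\ref{sec:poles} to treat noise of infinite width, and in Section~\ref{sec:decomp} to treat finite width. The appendices contain a truncation estimate and a controllability result.

\section{Main Result}\label{sec:main}

Let $\T=\R/2\pi\Z$ carry normalized Lebesgue measure, let $e_k=e^{ikx}$, and write $\hat f(k)$ for Fourier coefficients. We consider
\begin{equation}\label{eq:burgers}
 du_t+Au_t\,dt=\partial_x(u_t^2)\,dt+Q\,dW_t ,
\end{equation}
where $W$ is a cylindrical Brownian motion on $L^2(\T)$ and $Qe_k=q_ke_k$. The numbers $q_k=q_{-k}\ge0$ are bounded and $q_0=0$. Initial conditions have mean zero and lie in $H^{2/5}$. Solutions are global, and $\Pc_t(u_0,\cdot)$ denotes the law of $u_t$. The rougher initial conditions of \cite{MRS} enter $H^{2/5}$ instantly, so the Markov property extends our results to them.

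Let $\mu$ be the Gaussian invariant measure of the linear equation, whose $k$-th mode has variance $q_k^2/2k^2$. The set of \textsc{forced frequencies} and the \textsc{width} of the noise are
\[
 \Zc=\{k: q_k\neq0\},\qquad a=\liminf_{k\to\infty}\tfrac1k\log\tfrac1{q_k}\in[0,\infty].
\]
A \textsc{weight} is a concave nondecreasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. The noise is \textsc{regular} if $q_k\asymp e^{-\omega(|k|)}$ for some weight and all $k\ne0$. Regular noise has finite width. The family $Q\approx\exp(-cA^{\theta/2})$, by which we mean $q_k\asymp e^{-c|k|^\theta}$, is regular with $a=0$ if $0<\theta<1$, and regular with $a=c$ if $\theta=1$. It has $a=\infty$ if $\theta>1$.

Let $S_a=\{\zeta\in\C/2\pi\Z: 0<\im\zeta<a\}$. For $\zeta=(\zeta_1,\dots,\zeta_n)\in S_a^n$, set
\[
 \Phi_\zeta(x)=\prod_{j=1}^n\big(\cosh(\im\zeta_j)-\cos(x-\re\zeta_j)\big),
 \qquad p_\zeta=\Phi_\zeta'/\Phi_\zeta .
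\]
The function $p_\zeta$ is real on $\T$ and has poles at the points $\zeta_j$ and $\bar\zeta_j$. For $0<a<\infty$, let $\mu_n$ be the law of $z+p_\zeta$, where $z$ has law $\mu$ and $\zeta$ is independent and uniform on $S_a^n$. Thus $\mu_0=\mu$. Since $z$ is holomorphic in the strip of half-width $a$, the $\mu_n$ are mutually singular.

Call a measure \textsc{polynomial} if it is the law of a random distribution whose Fourier coefficients lie in a fixed finite sum of Wiener chaoses. All Gaussian measures are polynomial, as are the laws of finite tree expansions. We write $\sim$ for equivalence of measures.

\begin{theorem}\label{thm:main}
Fix any $t>0$ and any $u_0$.
\begin{enumerate}
\item If the noise is regular and $a=0$, then $\Pc_t(u_0,\cdot)\sim\mu$.
\item If the noise is regular and $a>0$, then $\Pc_t(u_0,\cdot)\sim\sum_{n\ge0}2^{-n}\mu_n$.
\item Suppose that $a=\infty$ and that $\Zc$ generates the group $\Z$. Then $u_t$ almost surely extends to a meromorphic function on $\C/2\pi\Z$ with infinitely many poles, all simple and of residue one. For a Borel set $\Gamma\subset S_\infty^n$, the probability that some $n$ distinct poles form a point of $\Gamma$ is positive if and only if $\Leb(\Gamma)>0$. The decay rate
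\[
 r(u_t)=\liminf_{k\to\infty}\tfrac1k\log\tfrac1{|\hat u_t(k)|}
\]
is finite and its law has a density. The measure $\Pc_t(u_0,\cdot)$ is singular with respect to every polynomial measure, and every measure under which the modes $k\geq1$ are independent.
\end{enumerate}
\end{theorem}

Although the Gaussian reference measure is lost when $a>0$, a common class of null sets survives.

\begin{theorem}\label{thm:hor}
Let $a>0$, with no regularity assumption. The measures $\Pc_t(u_0,\cdot)$, for all $t>0$ and all $u_0$, are mutually equivalent if and only if $\Zc$ generates $\Z$.
\end{theorem}

In the most degenerate case, this class has no trace of translation invariance.

\begin{theorem}\label{thm:rigid}
If $\Zc=\{\pm1\}$, then almost surely $u_t=\sum_jp_{\zeta_j}$, the sum running over the poles in $S_\infty$. Consequently, for every $N$, the modes above $N$ determine those below $N$. Moreover, $\Pc_t(u_0,\cdot)$ is singular with respect to each of its nonzero translates.
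\end{theorem}

An invariant measure is a mixture of transition probabilities, so it inherits these descriptions.

\begin{remark}[The case $Q\approx e^{-A}$]
Here Theorem~\ref{thm:main}(3) and Theorem~\ref{thm:hor} apply. By the Cameron--Martin theorem, two solutions of the linear equation have singular laws at a time $t<1$, unless their initial difference lies in the range of $A^{-1/2}e^{-(1-t)A}$. The equivalence in Theorem~\ref{thm:hor} is therefore produced by the nonlinearity.
\end{remark}

\begin{remark}[Intermittency]
In case (3), the spectrum of each sample decays exponentially, while that of the noise decays faster. Poles come arbitrarily close to $\T$ with positive probability. By Borel--Cantelli, no moment $\EE|\hat u_t(k)|^p$ then decays exponentially in $k$.
\end{remark}

\section{Central ideas in Theorems~\ref{thm:main} and~\ref{thm:hor}}\label{sec:ideas}

\subsection{Zeros of the Cole--Hopf transform}
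We write $u=\phi'/\phi$, where $\phi$ solves a linear equation with multiplicative noise, as in \cite{Sin,BCJ}. The function $\phi$ lies in a Banach algebra adapted to the noise, whose spectrum is the closed strip of half-width $a$. If $a=0$, positivity makes $\phi$ invertible in this algebra, and the time-shifted Girsanov method of \cite{MS05,MRS} applies. If $a>0$, then $\phi$ can vanish in the strip. For finite $a$, the zeros form a finite-dimensional system without noise, steered by the rest of the solution.

\subsection{Exact coupling}
To prove Theorem~\ref{thm:hor}, we alternate control and dissipation, as Lebeau and Robbiano \cite{LR} did for the heat equation. Split a short time interval in two. The propagator over the second half contracts by $e^{-\Lambda}$ off a finite-dimensional space $\Ec$, which is independent of the noise in the first half. Functions in $\Ec$ have appreciable mass at frequencies below $\Lambda^{3/5}$. We show that brackets reach frequency $N$ at a cost of only $e^{CN\log\Lambda}$. Hence two solutions at distance $e^{-\Lambda^{3/4}}$ can be coupled during the first half so that they agree on $\Ec$. They finish at distance of order $e^{-\Lambda}$, and iteration makes them meet in finite time.

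\subsection{Randomizing the initial condition}
Once Theorem~\ref{thm:hor} is known, almost sure statements can be checked for a random initial condition of our choice. We can then freeze the noise and use that $\phi_t$ is linear in $\phi_0$. For instance, the existence of infinitely many poles becomes a consequence of Picard's theorem.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the $L^2$ norm and the associated operator norm. We use the Carbery--Wright inequality \cite[Theorem 8]{CW} in the following form. There is a universal $C$ such that every nonzero $X\geq0$ in the sum of the Wiener chaoses of order at most $m$ satisfies
\begin{equation}\label{eq:CW}
 \Pb(X\le\varepsilon\,\EE X)\le Cm\,\varepsilon^{1/m}.
\end{equation}

\subsection{Function spaces}
For a weight $\omega$, let $H^s_\omega$ have squared norm $\sum_k(1+k^2)^se^{2\omega(|k|)}|\hat f(k)|^2$. Since $\omega$ is subadditive, the usual Sobolev product estimates hold in these spaces, with constants independent of $\omega$. Thus $\Ac=H^{7/5}_\omega$ is a Banach algebra, which acts on $H^s_\omega$ for $0\le s\le7/5$, and
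\begin{equation}\label{eq:prod}
 \|fg\|_{H^{3/10}_\omega}\lesssim\|f\|_{H^{2/5}_\omega}\|g\|_{H^{2/5}_\omega}.
\end{equation}
Let $\Xc$ be the real, mean zero part of $H^{2/5}_\omega$, and let $a_\omega=\lim\omega(k)/k$. Concavity gives $\omega(l)-\omega(k)\ge a_\omega(l-k)$ for $l\ge k$. In particular, elements of $\Ac$ extend continuously to $|\im z|\le a_\omega$. They are holomorphic inside and $\frac9{10}$-H\"older on each horizontal line.

\begin{lemma}\label{lem:algebra}
An element of $\Ac$ is invertible if and only if it has no zero in $|\im z|\le a_\omega$. For $|\im\zeta|<a_\omega$ and $s\ge0$, the operator $f\mapsto(f-f(\zeta))/(e_1-e^{i\zeta})$ is bounded on $H^s_\omega$ and holomorphic in $\zeta$.
\end{lemma}

\begin{proof}
The first claim is classical \cite{GRS}. A character of $\Ac$ is determined by its value $\lambda$ at $e_1$. The bound $|\lambda|^k\lesssim\|e_k\|_\Ac$ for $k\in\Z$ gives $|\log|\lambda||\le a_\omega$, so the characters are the evaluations on the strip.

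The $k$-th coefficient of the quotient is $\sum_{l>k}\hat f(l)e^{i\zeta(l-k-1)}$ if $k\ge0$, and $-\sum_{l\le k}\hat f(l)e^{i\zeta(l-k-1)}$ if $k<0$. After inserting the weights, this kernel is $O(e^{-(a_\omega-|\im\zeta|)|l-k|})$. Young's inequality gives the second claim.
\end{proof}

\subsection{The Cole--Hopf transform}
Let $\beta_k=\bar\beta_{-k}$ be complex Brownian motions with $\EE\beta_k(t)\bar\beta_l(t)=t\delta_{kl}$. Put
\[
 V_t=\sum_kv_k\beta_k(t)e_k,\qquad v_0=1,\quad v_k=q_k/|k|,\qquad\kappa=\tfrac12\sum_kv_k^2 .
\]
We realize the noise as $QW=\partial_xV$. Let $J_{s,t}$ be the propagator of the It\^o equation
\begin{equation}\label{eq:she}
 d\phi+A\phi\,dt=\phi\,dV .
\end{equation}
To define it pathwise, let $dZ+AZ\,dt=dV$ with $Z_0=0$. Then $\psi=e^{-Z}\phi$ solves
\begin{equation}\label{eq:psiZ}
 \partial_t\psi=\psi''+2Z'\psi'+(Z'^2-\kappa)\psi .
\end{equation}
The coefficients are bounded, so strict positivity is preserved. If $\phi_0>0$, then $u=\phi'/\phi$ solves \eqref{eq:burgers}. By \eqref{eq:prod} with $\omega=0$, it is the only solution continuous in $H^{2/5}$. The mode $v_0$ has no effect on $u$.

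\begin{lemma}\label{lem:reg}
Let $q_k\lesssim e^{-\omega(|k|)}$. Almost surely, $J_{s,t}$ is bounded from $H^{7/5}$ to $\Ac$ for all $s<t$, and is strongly continuous on $\Ac$, jointly in $s\le t$.
\end{lemma}

\begin{proof}
The process $Z$ is continuous in $\Ac$. The lower order terms in \eqref{eq:psiZ} therefore map $H^{7/5}_{\theta\omega}$ to $H^{3/10}_{\theta\omega}$, uniformly in $\theta\in[0,1]$. Fewer than two derivatives are lost, so Picard iteration with $\theta=1$ gives the continuity. For the first claim, let $\theta$ increase linearly from $0$ to $1$ during $[s,t]$. This adds $\omega(|k|)/(t-s)=O(|k|)$ to the symbol $-k^2$, and the same iteration applies.
\end{proof}

\subsection{Estimates for analytic noise}
In this subsection $a>0$. Fix $\sigma>0$ with $2\sigma<a$, and write $\|f\|_y^2=\sum e^{2y|k|}|\hat f(k)|^2$. Now $V$ is analytic in space, and $\psi=e^{-V}\phi$ solves
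\begin{equation}\label{eq:psiV}
 \partial_t\psi=\psi''+2V'\psi'+(V''+V'^2-\kappa)\psi .
\end{equation}
As in \cite{FT}, the energy estimate with an increasing width $y(t)$ gives
\begin{equation}\label{eq:energy}
 \frac{d}{dt}\log\|\psi_t\|_{y(t)}\lesssim1+\dot y^2+\Big(\sum_kk^2e^{y|k|}|\hat V_t(k)|\Big)^2 .
\end{equation}
Both formulas remain valid if a time-independent function is subtracted from $V$. Solutions of the adjoint equation satisfy them in reversed time, with $-V$ in place of $V$.

Let $\Kc_K=\{\phi\in C^1: K^{-1}\le\phi\le K,\ |\phi'|\le K\}$. For $\tau\le1$, the event
\[
 \Omega_\tau=\Big\{\sup_{t\le2\tau}\sum_k(1+|k|)^3e^{2\sigma|k|}|\hat V_t(k)|\le\tau^{1/4}\Big\}
\]
has probability at least $1-C\tau$. On this event, for $0\le s<t\le2\tau$,
\begin{equation}\label{eq:apriori}
\begin{gathered}
 \|J_{s,t}\|\le C,\qquad \|J_{s,t}f\|_{2\sigma}+\|J_{s,t}^*f\|_{2\sigma}\le e^{C/(t-s)}\|f\|,\\
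 J_{0,t}\Kc_K\subset\Kc_{K(1+C\tau^{1/4})} .
\end{gathered}
\end{equation}
The first line follows from \eqref{eq:energy} with $y$ zero or linear. The second follows from the maximum principle for $\psi$ and $\psi'$.

If $\phi$ is a positive solution and $\chi\in L^2$, the noise cancels in the product $m_s=\phi_s\,J^*_{s,t}\chi$. In reversed time, this product solves
\begin{equation}\label{eq:FP}
 \partial_sm=m''-2(um)' .
\end{equation}
The next lemma is the log-convexity argument of Bardos and Tartar \cite{BT}.

\begin{lemma}[Frequency bound]\label{lem:freq}
Let $m$ solve \eqref{eq:FP} on $[0,\tau]$, with $\tau\le1$, $|u|\le K$ and $0\neq m_0\in L^2$. Then $m_\tau\ne0$, and $\Nc_s=\|m_s\|^2/\|m_s\|^2_{H^{-1}}$ satisfies
\[
 \tau\Nc_\tau\lesssim_K1+\log_+\big(\|m_0\|/\|m_\tau\|_{H^{-1}}\big).
\]
\end{lemma}

\begin{proof}
The function $f=(1+A)^{-1/2}m$ solves $\dot f+(1+A)f=g$ with $\|g\|^2\lesssim\Nc\|f\|^2$. Hence
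\[
 \dot\Nc=\frac{2\langle(1+A-\Nc)f,g\rangle-2\|(1+A-\Nc)f\|^2}{\|f\|^2}\lesssim\Nc ,
\]
and $\frac d{ds}\log\|f\|=-\Nc+O(\sqrt{\Nc})$. So $\Nc$ stays bounded and $f$ cannot vanish. Also $\Nc_\tau\lesssim\Nc_s$ for $s\le\tau$, and integrating the last identity gives the bound.
\end{proof}

In particular $J_{s,t}^*$ is injective. Reading the chaos expansion backwards in time shows that $J_{s,t}^*$ and $J_{s,t}$ have the same law. So $J_{s,t}$ is almost surely injective as well.

\begin{lemma}[Dense range]\label{lem:dense}
Let $a>0$ and $q_k\lesssim e^{-\omega(|k|)}$. Almost surely, the functions $J_{0,t}e_k$ span a dense subspace of $\Ac$.
\end{lemma}

\begin{proof}
Let $\ell\in\Ac^*$ annihilate them. For $s<t$, the functional $\ell\circ J_{s,t}$ is bounded on $L^2$, by \eqref{eq:energy} and Lemma~\ref{lem:reg}. It annihilates the range of $J_{0,s}$, which is dense because $J_{0,s}^*$ is injective. So $\ell\circ J_{s,t}=0$. Letting $s\uparrow t$ gives $\ell=0$.
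\end{proof}

\section{Equivalence of Transition Measures}\label{sec:equiv}

Assume that $a>0$ and that $\Zc$ generates $\Z$. Fix a finite symmetric set $\Zc_0\subset\Zc\cup\{0\}$ which contains $0$ and generates $\Z$. Throughout, $\Lambda$ is a sufficiently large integer, constants do not depend on it, and
\[
 \tau=\Lambda^{-1/10},\quad N=\Lambda^{3/5},\quad L=\Lambda^2,\quad\delta=\Lambda^{-20},\quad\delta'=\Lambda^{-30}.
\]

\subsection{A matrix model}
The Malliavin matrix involves the product of a forward and a backward solution, which is not adapted. After truncation, however, their tensor product solves a forward linear SDE of dimension polynomial in $\Lambda$. We will prove a bound for all initial conditions of this SDE at once, so that adaptedness plays no role.

Let $\Pi$ be the projection onto the span of $\{e_l:|l|\le L\}$. On this space, define commuting unitaries by $M_ke_l=e_{l+k}$, with indices modulo $2L+1$. With $T_ye_l=e^{y|l|}e_l$, we have $\|T_yM_kT_{-y}\|\le e^{|yk|}$. Let $G_{s,t}$ be the propagator of
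\[
 d\phi+A\phi\,dt=\sum_kv_kM_k\phi\,d\beta_k ,
\]
and write $G_s=G_{0,s}$. For a matrix $R$, It\^o's formula shows that $R_s=G_sRG_s^{-1}$ solves
\begin{equation}\label{eq:R}
 dR_s=\Lc R_s\,ds+\sum_kv_k\Bc_kR_s\,d\beta_k ,
\end{equation}
where
\[
 \Lc R=[R,A]+\sum_kv_k^2(R-M_kRM_{-k}),\qquad \Bc_kR=[M_k,R].
\]
The operator $\Lc$ has norm $O(\Lambda^4)$, both for $\|\cdot\|_\HS$ and for $|R|_\sigma=\|T_\sigma RT_\sigma\|_\HS$.

Since the $M_k$ commute, $\tr(M_j\Lc\Bc_kR)=\tr([[A,M_j],M_k]R)$. If $|j|+|k|\le L/2$, the double commutator agrees with $2jkM_{j+k}$ on each $e_l$ with $|l|\le L/2$. This gives the bracket relation
\begin{equation}\label{eq:bracket}
 \tr(M_j\Lc\Bc_kR)=2jk\,\tr(M_{j+k}R)+O\big(L^3e^{-\sigma L/2}|R|_\sigma\big).
\end{equation}
For $c\in\{1,2\}$, let $\Rc_c$ be the set of matrices with
\[
 \|R\|_\HS\le c\Lambda,\qquad|R|_\sigma\le ce^{2\Lambda},\qquad\max_{|j|\le N}|\tr(M_jR)|\ge(c\Lambda)^{-1}.
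\]

\begin{lemma}[Cost of the brackets]\label{lem:one}
There is $C$ such that, for every $R\in\Rc_2$,
\[
 \Pb\Big(\sum_{k\in\Zc_0}\int_0^{\delta'}|\tr(M_kR_s)|^2ds\ge\Lambda^{-CN}\Big)\ge\frac12 .
\]
\end{lemma}

\begin{proof}
Choose $|j|\le N$ with $|\tr(M_jR)|\ge1/2\Lambda$. Write $j=k_0+\dots+k_n$ with $k_i\in\Zc_0$ and $n\geq0$ minimal. No proper partial sum vanishes, and $n+2\le n_*$ for an integer $n_*\asymp N$ independent of $j$. Define $o(s)=\tr(M_{k_0}R_s)$ and
\[
 \Theta(t_0,\dots,t_n)=\tr\big(M_{k_0}e^{t_1\Lc}\Bc_{k_1}\cdots e^{t_n\Lc}\Bc_{k_n}e^{t_0\Lc}R\big).
\]
Iterating the mild form of \eqref{eq:R} expands $o(s)$ in orthogonal iterated integrals. The one indexed by $(k_1,\dots,k_n)$ has kernel $v_{k_1}\cdots v_{k_n}\Theta$, where the $t_i$ are the gaps between consecutive times. With $\varepsilon=\delta'/n_*$, it follows that
\begin{equation}\label{eq:kernel}
 \EE\int_0^{\delta'}|o(s)|^2ds\ge C^{-n}\|\Theta\|^2_{L^2([0,\varepsilon]^{n+1})}.
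\end{equation}

Applying \eqref{eq:bracket} $n$ times gives
\[
 \partial_{t_1}\cdots\partial_{t_n}\Theta(0)=\gamma\tr(M_jR)+O\big(\Lambda^{Cn_*}e^{2\Lambda-\sigma L/2}\big),
\]
where $\gamma$ is a nonzero integer. This derivative therefore has modulus at least $1/4\Lambda$.

Let $\Theta_*$ be the Taylor polynomial of $\Theta$ of degree $p=3n_*$. On the cube $[0,\varepsilon]^{n+1}$,
\[
 |\Theta-\Theta_*|\lesssim2^n\Lambda^2(C\Lambda^4\delta')^{p},\qquad\text{so}\qquad|\Theta-\Theta_*|\le\Lambda^{-70n_*}.
\]
By Markov's inequality for polynomials, the functionals $P\mapsto P(0)$ and $P\mapsto P'(0)$ have norm at most $Cp^3\varepsilon^{-3/2}\le\Lambda^{50}$ on the polynomials of degree at most $p$ in $L^2(0,\varepsilon)$. Using this in each variable gives $1/4\Lambda\le\Lambda^{50(n+1)}\|\Theta_*\|_{L^2}$. Hence $\|\Theta\|_{L^2}\ge\Lambda^{-50n_*}$. By \eqref{eq:kernel}, the norm of $o$ in $L^2(\Pb\otimes ds)$ is at least $\Lambda^{-51n_*}$.

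Let $o_*$ be the projection of $o$ onto the chaoses of order at most $10n_*$. The $i$-th chaos of $o(s)$ has norm $O(\Lambda^2(C\delta')^{i/2})$, so $o-o_*$ has norm at most $\Lambda^{-140n_*}$. Apply \eqref{eq:CW} to $X=\int_0^{\delta'}|o_*|^2ds$, which has order at most $20n_*$. We obtain
\[
 \Pb\big(X\le\Lambda^{-20n_*}\EE X\big)\lesssim n_*/\Lambda\longrightarrow0 .
\]
Together with Chebyshev's inequality for $o-o_*$, this shows that $\|o\|_{L^2(0,\delta')}\ge\Lambda^{-62n_*}$ with probability at least $1/2$.
\end{proof}

\begin{proposition}[Uniform observability]\label{prop:obs}
With probability at least $1-\Lambda^{-1}$, we have both
\begin{equation}\label{eq:near}
 \|T_y(G_s^{\pm1}-1)T_{-y}\|\le\Lambda^{-5}\qquad\text{for }s\le\delta,\ y\in\{0,\pm\sigma\},
\end{equation}
and
\begin{equation}\label{eq:obs}
 \sum_{k\in\Zc_0}\int_0^\delta|\tr(M_kR_s)|^2ds\ge\Lambda^{-CN}\qquad\text{for all }R\in\Rc_1 .
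\end{equation}
\end{proposition}

\begin{proof}
Doob's and Gronwall's inequalities give
\[
 \EE\sup_{s\le\delta}\|T_y(G_s-1)T_{-y}\|_\HS^2\lesssim L(\delta+L^4\delta^2)\lesssim\Lambda^{-18}.
\]
Using a Neumann series for the inverse, \eqref{eq:near} fails with probability $O(\Lambda^{-8})$.

Fix $R\in\Rc_1$. As long as \eqref{eq:near} holds, $R_s$ remains in $\Rc_2$. Divide $[0,\delta]$ into $\Lambda^{10}$ intervals of length $\delta'$. By the Markov property, the probability that \eqref{eq:near} holds while the bound of Lemma~\ref{lem:one} fails on every interval is at most $2^{-\Lambda^{10}}$.

The space of matrices has dimension $O(\Lambda^4)$. So $\Rc_1$ contains an $e^{-\Lambda}$-net, for $\|\cdot\|_\HS$, with at most $e^{C\Lambda^5}$ elements. A union bound proves \eqref{eq:obs} on the net. Under \eqref{eq:near}, passing to a nearest point of the net changes each trace by $O(\Lambda e^{-\Lambda})$, which is negligible compared with $\Lambda^{-CN}$.
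\end{proof}

\subsection{The Malliavin matrix}
Let $\Ec$ be the real span of the eigenfunctions of $J_{\tau,2\tau}^*J_{\tau,2\tau}$ with eigenvalue at least $e^{-2\Lambda}$, and let $\Pi_\Ec$ be the projection onto it. This space depends only on the noise increments in $[\tau,2\tau]$. On $\Omega_\tau$, the smoothing bound in \eqref{eq:apriori} gives $\dim\Ec\lesssim\Lambda$.

Condition on these increments. The vector $Y=\Pi_\Ec\phi_\tau$ is then a functional of the noise in $[0,\tau]$, and its Malliavin matrix is given by
\begin{equation}\label{eq:malliavin}
 \langle\Mc\rho,\rho\rangle=\sum_kv_k^2\int_0^\tau|\hat m_s(k)|^2ds,\qquad m_s=\phi_s\,J_{s,\tau}^*\rho,\quad\rho\in\Ec .
\end{equation}
From now on constants may depend on $K$.

\begin{proposition}\label{prop:mall}
If $\phi_0\in\Kc_K$, then $\Mc\ge\lambda:=\exp(-\Lambda^{2/3})$ with probability at least $1-C\tau$.
\end{proposition}

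\begin{proof}
Let $s_0=\tau-\delta$. We work on $\Omega_\tau$ and on the event of Proposition~\ref{prop:obs} for the interval $[s_0,\tau]$. Let $\rho\in\Ec$ have norm one. Then $\rho=J_{\tau,2\tau}^*\chi$ with $\|\chi\|\le e^\Lambda$, so \eqref{eq:apriori} gives
\begin{equation}\label{eq:analytic}
 \|\rho\|_{2\sigma}\le e^{\Lambda+C/\tau},\qquad\|\phi_s\|_{2\sigma}\le e^{C/\tau}\quad\text{for }s\in[s_0,\tau].
\end{equation}
Extend $m$ to $[0,2\tau]$ by $m_s=\phi_sJ^*_{s,2\tau}\chi$. We have $\|m_{2\tau}\|\lesssim e^\Lambda$ and $\|m_\tau\|\asymp1$. Lemma~\ref{lem:freq}, applied backwards from $2\tau$ to $\tau$, gives $\|m_\tau\|_{H^{-1}}^2\gtrsim\tau/\Lambda=\Lambda^{-11/10}$. The frequencies above $N$ contribute only $O(\Lambda^{-6/5})$ to this quantity. Therefore
\begin{equation}\label{eq:lowmode}
 \max_{|j|\le N}|\hat m_\tau(j)|\gtrsim\Lambda^{-11/20}.
\end{equation}

For $s\in[s_0,\tau]$, define the rank one matrix
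\[
 R_sf=\langle f,G_{s,\tau}^*\Pi\rho\rangle\,G_{s_0,s}\Pi\phi_{s_0}.
\]
Then $R_s=G_{s_0,s}R_{s_0}G_{s_0,s}^{-1}$. Consider the norms of $J_{s_0,s}-G_{s_0,s}\Pi$ and $J^*_{s,\tau}-G^*_{s,\tau}\Pi$ as operators from $\|\cdot\|_{2\sigma}$ to $L^2$. By Lemma~\ref{lem:trunc}, outside an event of probability $O(e^{-\sigma L})$ they are at most $e^{-\sigma L/2}$, both in $L^2(ds)$ and at $s=\tau$. This event does not depend on $\rho$. We also have $\|(M_k\Pi-e_k)f\|\lesssim e^{-2\sigma(L-|k|)}\|f\|_{2\sigma}$. With \eqref{eq:analytic}, we conclude that for $|k|\le N$
\[
 \tr(M_kR_s)=\hat m_s(-k)+O(e^{-\Lambda}),
\]
both in $L^2(ds)$ and at $s=\tau$.

In particular, the traces $\tr(M_jR_\tau)$ satisfy the lower bound \eqref{eq:lowmode}. By \eqref{eq:near} and \eqref{eq:analytic}, this implies $R_{s_0}\in\Rc_1$. Now \eqref{eq:obs} and \eqref{eq:malliavin} give $\langle\Mc\rho,\rho\rangle\gtrsim\Lambda^{-CN}$, which exceeds $\lambda$ for large $\Lambda$.
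\end{proof}

\subsection{Coupling}

\begin{proposition}[One step]\label{prop:step}
Let $\phi_0,\tilde\phi_0\in\Kc_K$ satisfy $\|\phi_0-\tilde\phi_0\|\le\exp(-\Lambda^{3/4})$. The two solutions can be coupled so that, with probability at least $1-C\tau$, they both lie in $\Kc_{K(1+C\tau^{1/4})}$ at time $2\tau$ and $\|\phi_{2\tau}-\tilde\phi_{2\tau}\|\le Ce^{-\Lambda}$.
\end{proposition}

\begin{proof}
Condition on the increments in $[\tau,2\tau]$, and suppose that $1\le n=\dim\Ec\lesssim\Lambda$; if $n=0$ there is nothing to match. For $\theta\in[0,1]$, let
\[
 Y_\theta=\Pi_\Ec J_{0,\tau}\big((1-\theta)\phi_0+\theta\tilde\phi_0\big),
\]
with Malliavin matrix $\Mc_\theta$. Choose a smooth $\vartheta$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Set
\[
 \chi_\theta=\vartheta\big(\tr(1+8n\Mc_\theta/\lambda)^{-1}\big).
\]
Then $\chi_\theta=1$ if $\Mc_\theta\ge\lambda$, and $\chi_\theta=0$ unless $\Mc_\theta\ge\lambda/8n$. Write $D$ for the Malliavin derivative, $D^*$ for its adjoint, and $U_\theta=\chi_\theta\langle DY_\theta,\Mc_\theta^{-1}\partial_\theta Y_\theta\rangle$. For $f\in C^1_b(\Ec)$, integration by parts gives
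\[
 \partial_\theta\EE[\chi_\theta f(Y_\theta)]=\EE\big[f(Y_\theta)(\partial_\theta\chi_\theta+D^*U_\theta)\big].
\]

The $i$-th chaos of $J_{0,\tau}g$ has norm at most $C^i\|g\|/\sqrt{i!}$. By hypercontractivity, $J_{0,\tau}g$ and its first two Malliavin derivatives are $O(\|g\|)$ in every $L^p(\Pb)$. Since $D^*$ is bounded from $\mathbb D^{1,2}$ to $L^2$ \cite[Proposition 1.3.1]{Nua},
\[
 \EE|\partial_\theta\chi_\theta+D^*U_\theta|\lesssim(n/\lambda)^C\|\phi_0-\tilde\phi_0\|\le\tau .
\]
The conditional laws of $Y_0$ and $Y_1$ are thus within $C\tau+\EE(2-\chi_0-\chi_1)$ in total variation. By Proposition~\ref{prop:mall}, the average of this bound is $O(\tau)$.

We can therefore couple the two noises so that, with probability $1-O(\tau)$, their increments in $[\tau,2\tau]$ agree and $\Pi_\Ec\phi_\tau=\Pi_\Ec\tilde\phi_\tau$. The restriction of $J_{\tau,2\tau}$ to $\Ec^\perp$ has norm at most $e^{-\Lambda}$. Intersecting with the event $\Omega_\tau$ for each noise finishes the proof.
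\end{proof}

Let $\mathcal T_t$ be the transition semigroup of \eqref{eq:she}.

\begin{proposition}\label{prop:she}
The measures $\mathcal T_t(\phi_0,\cdot)$, for $t>0$ and strictly positive $\phi_0\in H^{7/5}$, are mutually equivalent.
\end{proposition}

\begin{proof}
Fix $t$ and $K$. Put $\Lambda_j=2^j\Lambda$, $\tau_j=\Lambda_j^{-1/10}$, $t_j=2\sum_{i<j}\tau_i$ and $K_j=K\prod_{i<j}(1+C\tau_i^{1/4})$. For large $\Lambda$ we have $t_j<t$ and $K_j\le2K$ for all $j$. Let $f$ be Lipschitz on $L^2$ with $|f|\le1$. Let $\Delta_j$ be the supremum of $|\mathcal T_{t-t_j}f(\phi)-\mathcal T_{t-t_j}f(\tilde\phi)|$ over $\phi,\tilde\phi\in\Kc_{K_j}$ at distance at most $\exp(-\Lambda_j^{3/4})$.

Proposition~\ref{prop:step} gives $\Delta_j\le\Delta_{j+1}+C\tau_j$. Since $f$ is Lipschitz, $\Delta_j\to0$. Hence $\Delta_0\lesssim\Lambda^{-1/10}$, with a constant independent of $f$. So $\phi\mapsto\mathcal T_t(\phi,\cdot)$ is continuous in total variation on $\Kc_K$.

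We conclude by Khasminskii's argument. Suppose that $\mathcal T_t(\phi_0,B)>0$, and let $0<s<t\wedge\tilde t$. By the Markov property, $\mathcal T_s(\phi_1,B)>0$ for some smooth positive $\phi_1$. The same then holds on a $C^1$ neighborhood of $\phi_1$. By Lemma~\ref{lem:control}, the solution from any $\tilde\phi_0$ lies in this neighborhood at time $\tilde t-s$ with positive probability. Thus $\mathcal T_{\tilde t}(\tilde\phi_0,B)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hor}]
Sufficiency follows from Proposition~\ref{prop:she} and $u=\phi'/\phi$. If $\Zc\subset g\Z$ with $g\ge2$, then $J_{0,t}$ is injective and commutes with translation by $2\pi/g$. So $u_t$ has period $2\pi/g$ if and only if $u_0$ does, and equivalence fails.
\end{proof}

\section{The Poles of the Solution}\label{sec:poles}

In this section $\Zc$ generates $\Z$, and $\omega$ is a weight with $a_\omega>0$ and $q_k\lesssim e^{-\omega(|k|)}$. When $a=\infty$, every weight $\omega(k)=yk$ with $y>0$ qualifies, so $\phi_t$ is entire by Lemma~\ref{lem:reg}.

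Let $f_1,f_2,\dots$ enumerate $1,\cos x,\sin x,\cos2x,\dots$. Let the $c_i$ be uniform on $[-1,1]$, independent of each other and of the noise. By Proposition~\ref{prop:she}, it suffices to prove almost sure statements for
\begin{equation}\label{eq:random}
 \phi_t=J1+\sum_{i\ge1}4^{-i}c_i\,Jf_i,\qquad J=J_{0,t}.
\end{equation}
By Fubini's theorem, we may freeze a realization of $J$ for which Lemmas~\ref{lem:reg} and~\ref{lem:dense} hold. Note that the zeros of $\phi_t$ avoid $\T$ and come in conjugate pairs.

\begin{lemma}[General position]\label{lem:generic}
Fix a Lebesgue null set $\Gamma\subset S_{a_\omega}^n$. Almost surely, $\phi_t$ has no zero on the line $\im z=a_\omega$, has no multiple zero in $S_{a_\omega}$, and has no $n$ distinct zeros forming a point of $\Gamma$.
\end{lemma}

\begin{proof}
Each exceptional event says that $\ell_z(\phi_t)=0$ for some parameter $z$. In the three cases, $\ell_z(f)$ is
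\[
 f(z)\in\R^2,\qquad(f(z),f'(z))\in\R^4,\qquad(f(z_1),\dots,f(z_n))\in\R^{2n}.
\]
Write $\R^p$ for the target. The points and their conjugates are distinct, so by interpolation $\ell_z$ maps the real trigonometric polynomials onto $\R^p$. By Lemma~\ref{lem:dense}, near any given parameter there are $p$ indices $i$ for which the vectors $\ell_z(Jf_i)$ form a basis. Countably many such neighborhoods suffice.

Condition on the remaining $c_i$. The equation $\ell_z(\phi_t)=0$ then says that the $p$ chosen coefficients equal $g(z)$, for a fixed function $g$. The possible values form, respectively, a $\frac9{10}$-H\"older curve in $\R^2$, a smooth image of a planar domain in $\R^4$, and a smooth image of part of $\Gamma$ in $\R^{2n}$. All three sets are Lebesgue null.
\end{proof}

\begin{lemma}\label{lem:infinite}
If $a=\infty$, then $\phi_t$ almost surely has infinitely many zeros in $\C/2\pi\Z$.
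\end{lemma}

\begin{proof}
Suppose that, for some $n$, the set $B$ of sequences $c$ for which \eqref{eq:random} has at most $n$ zeros has positive measure. By Fubini's theorem, there is $c^*\in B$ such that every coordinate line through $c^*$ meets $B$ in a set of positive length. Let $\phi^*$ be the corresponding function.

Regard $g_i=Jf_i/\phi^*$ as a meromorphic function of $e^{iz}\in\C\setminus\{0\}$. It takes uncountably many values at most $n$ times. By the great Picard theorem it is rational, and its degree is then at most $n$. Its poles lie among $0$, $\infty$ and the finitely many zeros of $\phi^*$. So all the $g_i$, and hence all the $Jf_i$, lie in a finite-dimensional space. This contradicts Lemma~\ref{lem:dense}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
The poles of $u_t$ are the zeros of $\phi_t$, and the residues are their multiplicities. The two lemmas give the first assertion and show that null sets $\Gamma$ are avoided.

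Let $\Leb(\Gamma)>0$, and let $\zeta^*$ be a density point of $\Gamma$ with distinct entries. Start from $\phi_0=\Phi_\zeta$, with $\zeta$ uniform in a small ball around $\zeta^*$. These initial conditions lie in a finite-dimensional space. On that space, Lemma~\ref{lem:reg} shows that $J_{0,t}$ tends to the identity as $t\to0$, uniformly on every strip. By the implicit function theorem, $J_{0,t}\Phi_\zeta$ has $n$ zeros which, as a function of $\zeta$, converge in $C^1$ to the identity. For small $t$ they therefore lie in $\Gamma$ with positive probability. Theorem~\ref{thm:hor} extends this to all $t$ and $u_0$.

By the Cauchy--Hadamard formula, $r(u_t)$ is the distance from $\T$ to the nearest pole. It is finite, and the case $n=1$ shows that its law has a density.

For the singularity, it now suffices to show that $r$ is almost surely constant under each of the stated measures. For independent modes this is Kolmogorov's zero-one law. For a polynomial measure of order $m$, combine \eqref{eq:CW} with Chebyshev's inequality and Borel--Cantelli. Almost surely, for all large $k$,
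\[
 k^{-4m}\,\EE|\hat u(k)|^2\le|\hat u(k)|^2\le k^2\,\EE|\hat u(k)|^2 ,
\]
so $r$ is deterministic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Apply \eqref{eq:energy} on $s\in[0,t]$ with $V_s-V_t$ in place of $V_s$, so that $\psi_t=\phi_t$. Almost surely, the sum in \eqref{eq:energy} is $O((t-s)^{1/3}e^{y})$. For $\varepsilon\le1$, choose
\[
 e^{y(s)}=\Big(\frac{t+\varepsilon}{t-s+\varepsilon}\Big)^{4/3}.
\]
The right side of \eqref{eq:energy} is then $O((t-s+\varepsilon)^{-2})$. Integrating gives $\log\|\phi_t\|_y\lesssim e^{3y/4}$ for large $y$.

As a function of $\lambda=e^{iz}$, the function $\phi_t$ thus has order at most $3/4$ at $0$ and at $\infty$. By Jensen's formula, its zeros outside the unit disc have a canonical product $P$ of genus zero and order at most $3/4$. The quotient of $\phi_t$ by $P(\lambda)\overline{P(1/\bar\lambda)}$ has no zeros and is positive on the unit circle. So it equals $e^g$ with $g$ holomorphic on $\C\setminus\{0\}$. The minimum modulus theorem gives $\re g\le|\lambda|^{4/5}$ on arbitrarily large circles, and symmetrically on small ones. Hence $g$ is constant. Taking logarithmic derivatives gives $u_t=\sum_jp_{\zeta_j}$.

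Adding a trigonometric polynomial does not move the poles, so the high modes determine $u_t$. Finally, let $h\ne0$, and suppose that $u$ and $u+h$ are both sums of this form. Then $h$ is meromorphic. It is not entire, since otherwise the two sums would have the same terms. Fix a pole $z_0$ of $h$. The sums with no pole at $z_0$ form a set of full measure, which is disjoint from its translate by $h$.
\end{proof}

\section{A Decomposition into Poles and a Gaussian Field}\label{sec:decomp}

In this section the noise is regular with weight $\omega$, so that $a=a_\omega$.

\subsection{The pole equations}
Let $\zeta\in S_a^n$ have distinct entries. Put $\zeta_{n+j}=\bar\zeta_j$ and $\gamma_j(x)=\frac12\cot\frac{x-\zeta_j}2$, so that $p_\zeta=\sum_{j\le2n}\gamma_j$. The functions $\gamma_j'+\gamma_j^2$ and, for $l\neq j$, $\gamma_j\gamma_l-\gamma_l(\zeta_j)(\gamma_j-\gamma_l)$ are constant. It follows that $u=p_\zeta+w$ solves \eqref{eq:burgers} whenever
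\begin{equation}\label{eq:poles}
 \dot\zeta=b(\zeta,w),\qquad dw+Aw\,dt=F(\zeta,w)\,dt+Q\,dW ,
\end{equation}
where
\begin{align*}
 b_j(\zeta,w)&=-2w(\zeta_j)-2\sum_{l\le 2n,\ l\ne j}\gamma_l(\zeta_j),\\
 F(\zeta,w)&=\partial_x\Big(w^2+2\sum_{j\le2n}(w-w(\zeta_j))\gamma_j\Big).
\end{align*}
Without noise and with $w=0$, these are the classical pole equations of \cite{CC}. By \eqref{eq:prod} and Lemma~\ref{lem:algebra}, $b$ and $F$ are smooth in $\zeta$ and polynomial in $w\in\Xc$, with values in $\C^n$ and $H^{-7/10}_\omega$. We allow $n=0$, in which case every statement about $\zeta$ is void.

\begin{proposition}[Local structure]\label{prop:local}
Fix $\zeta^*\in S_a^n$ with distinct entries, and $\varrho\ge1$. There are $\eta,\tau_0>0$ such that the following holds whenever $\tau\le\tau_0$ and $(\zeta_0,w_0)$ lies in
\[
 \mathcal U=\{|\zeta-\zeta^*|<\eta\}\times\{\|w\|_\Xc\le\varrho\}.
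\]
\begin{enumerate}
\item On the event that the solution of \eqref{eq:poles} stays in $\mathcal U$ until time $\tau$, the law of $(\zeta_\tau,w_\tau)$ is absolutely continuous with respect to $\Leb\otimes\mu$.
\item If $B\subset\{|\zeta-\zeta_0|\le\tau\}\times\{\|w\|_\Xc\le\varrho\}$ and $(\Leb\otimes\mu)(B)>0$, then with positive probability the solution exists until time $\tau$ and $(\zeta_\tau,w_\tau)\in B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varrho'=C_1\varrho$, where $C_1\geq1$ depends only on $\zeta^*$ and is fixed below. Let $\chi$ be a product of smooth cutoffs in $\zeta$ and $w$. We take it equal to one for $|\zeta-\zeta^*|\le2\eta$, $\|w\|_\Xc\le\varrho'$, and supported in $|\zeta-\zeta^*|\le3\eta$, $\|w\|_\Xc\le2\varrho'$. Replace $F$ and $b$ by
\[
 \bar F=\chi F,\qquad\bar b=b(\zeta^*,w)+\chi\cdot\big(b(\zeta,w)-b(\zeta^*,w)\big).
\]
The modified system is globally Lipschitz and $\bar F$ is bounded. The last term of $\bar b$ and its derivative in $w$ are $O_{\varrho'}(\eta)$.

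We now use the time shift of \cite{MS05,MRS}. For the modified system, define a process $z$ by the first equation in
\begin{equation}\label{eq:volterra}
 w_t=z_t+\int_{(2t-\tau)_+}^te^{-(t-s)A}\bar F(\zeta_s,w_s)\,ds,\qquad
 \zeta_t=\zeta_0+\int_0^t\bar b(\zeta_s,w_s)\,ds .
\end{equation}
Then $z_0=w_0$ and $z_\tau=w_\tau$. A change of variables shows that $dz+Az\,dt=\tilde F_t\,dt+Q\,dW$, with the adapted drift
\[
 \tilde F_t=2\cdot\mathbf 1_{t\ge\tau/2}\,e^{-(\tau-t)A}\bar F(\zeta_{2t-\tau},w_{2t-\tau}).
\]
We have the deterministic bound $\|Q^{-1}\tilde F_t\|\lesssim(\tau-t)^{-7/20}$, which is square integrable. By Novikov's criterion and Girsanov's theorem, the law of $z$ on $C([0,\tau];\Xc)$ is equivalent to that of the solution of the linear equation started from $w_0$.

For small $\tau$, the system \eqref{eq:volterra} is a contraction and determines $(\zeta,w)$ from $z$. As functions of $z$, the paths $w-z$ and $\zeta$ have Lipschitz constants $O(\tau^{9/20})$ and $O(\tau)$. The path $w-z$ is itself $O(\tau^{9/20})$. Since only null sets matter, we may now assume that $z$ solves the linear equation. By the Feldman--H\'ajek theorem, the law of $z_\tau$ is equivalent to $\mu$.

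Choose real, mean zero trigonometric polynomials $g_1,\dots,g_{2n}$ such that the vectors $(-2g_i(\zeta_j^*))_{j\le n}$ form the standard basis of $\C^n=\R^{2n}$. Choose $\vartheta\in C_c^\infty(0,1)$ with integral one. The paths $\vartheta(t/\tau)g_i$ are Cameron--Martin directions. Hence
\[
 z_t=z_t^\perp+\vartheta(t/\tau)\sum_ic_ig_i ,
\]
where $c$ is a centered nondegenerate Gaussian vector independent of $z^\perp$, and $z^\perp_\tau=z_\tau$.

For fixed $z^\perp$, put $\Psi(c)=(\zeta_\tau-\zeta_0)/\tau$. Choose first $\eta$ and then $\tau_0$ small. By the estimates above, $\Psi(c)-c$ then has Lipschitz constant at most $1/2$. So $\Psi$ is a bi-Lipschitz bijection of $\R^{2n}$, and the law of $\zeta_\tau$ given $z^\perp$ is equivalent to Lebesgue measure. For the modified system, the law of $(\zeta_\tau,w_\tau)$ is therefore equivalent to $\Leb\otimes\mu$. This proves (1).

For (2), condition on $z_\tau=w$ with $\|w\|_\Xc\le\varrho$. Then $z^\perp$ is a centered Gaussian path plus
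\[
 \frac{\sinh((\tau-t)A)}{\sinh(\tau A)}\,w_0+\frac{\sinh(tA)}{\sinh(\tau A)}\,w ,
\]
which has norm at most $2\varrho$. So $\sup_t\|z^\perp_t\|_\Xc\le3\varrho$ with positive conditional probability. On this event, $|\Psi(c)|\le1$ implies $|c|\le C\varrho$, where $C$ depends only on $\zeta^*$. For a suitable $C_1$ and small $\tau_0$, we then have $\chi=1$ along the whole path. By the previous paragraph, such paths end in $B$ with positive probability.
\end{proof}

\subsection{Identification of the null sets}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1) and (2)]
Almost surely, the zeros of $\phi_t$ in $|\im z|\le a$ are simple, avoid the boundary, and hence are finite in number. This is Lemma~\ref{lem:generic} if $a>0$. If $a=0$, there are no such zeros by positivity. Since $s\mapsto\phi_s$ is continuous in $\Ac$, the same holds for $s$ near $t$, and the zeros $\zeta_s\in S_a^n$ move continuously. By Lemma~\ref{lem:algebra}, $\phi_s/\Phi_{\zeta_s}$ is a continuous path of invertible elements of $\Ac$. Thus $u_s=p_{\zeta_s}+w_s$ with $w$ continuous in $\Xc$. By uniqueness for \eqref{eq:burgers}, the pair $(\zeta,w)$ solves \eqref{eq:poles}.

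For each $n$ and each integer $\varrho$, countably many of the balls in Proposition~\ref{prop:local} cover all configurations of $n$ distinct points. Almost surely, then, $(\zeta,w)$ stays in one of countably many sets $\mathcal U$ throughout $[t-\tau,t]$, for some rational $\tau\le\tau_0$. The Markov property and part (1) of the proposition give
\[
 \Pc_t(u_0,\cdot)\ll\sum_n2^{-n}\mu_n ,
\]
where only $n=0$ occurs if $a=0$.

For the converse, first let $a=0$ and $\mu(B)>0$. Choose $\varrho$ so large that $B$ meets the ball of radius $\varrho$ in $\Xc$ in a set of positive measure, and that $u$ stays in this ball during $[t/2,t]$ with positive probability. Part (2) of the proposition, applied from time $t-\tau$, gives $\Pc_t(u_0,B)>0$.

Now let $a>0$ and $\mu_n(B)>0$. There are $\varrho$, and $\zeta^*$ with distinct entries, such that
\[
 \{(\zeta,w):p_\zeta+w\in B,\ |\zeta-\zeta^*|\le\tau,\ \|w\|_\Xc\le\varrho\}
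\]
has positive measure for every $\tau>0$. Part (2) of the proposition gives $\Pc_\tau(p_{\zeta^*},B)>0$ for small $\tau$. Theorem~\ref{thm:hor} then gives $\Pc_t(u_0,B)>0$.
\end{proof}

\section{Discussion}

The prediction of \cite{MRS} holds in two senses. A bracket condition decides whether the transition probabilities are equivalent. At finite positive width, the equation literally splits into a finite-dimensional hypoelliptic system and a part with Gaussian null sets. At infinite width the analogy has a limit, since no Gaussian or polynomial measure can serve as a reference.

Several questions remain open. When $a=\infty$, we have described the common class of null sets but have no explicit formula for a measure in it. We do not know whether the poles determine the solution when $Q\approx e^{-A}$, as they do in Theorem~\ref{thm:rigid}. Finally, our proofs rely on the Cole--Hopf transform. They do not address the corresponding question for the Navier--Stokes equations, which is also raised in \cite{MRS}.

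\appendix

\section{The truncation error}

\begin{lemma}\label{lem:trunc}
For $0\le t-s\le1$, the norms of $J_{s,t}-G_{s,t}\Pi$ and $J_{s,t}^*-G_{s,t}^*\Pi$, as operators from $\|\cdot\|_{2\sigma}$ to $L^2$, have second moment $O(e^{-2\sigma L})$.
\end{lemma}

\begin{proof}
Let $f_t=J_{s,t}f$. Since $\sum v_k^2e^{2\sigma|k|}<\infty$, It\^o's formula gives $\EE\|f_t\|_\sigma^2\lesssim\|f\|_\sigma^2$. The operators $\Pi e_k$ and $M_k\Pi$ agree on frequencies $|l|\le L-|k|$, so
\[
 \|\Pi(e_kf_t)-M_k\Pi f_t\|\lesssim e^{-\sigma(L-|k|)}\|f_t\|_\sigma .
\]
Apply It\^o's formula and Gronwall's inequality to $\Pi f_t-G_{s,t}\Pi f$, and add the tail $(1-\Pi)f_t$. This yields $\EE\|f_t-G_{s,t}\Pi f\|^2\lesssim e^{-2\sigma L}\|f\|_\sigma^2$. Summing over the orthonormal basis $f=e^{-2\sigma|l|}e_l$ bounds the Hilbert--Schmidt norm. By time reversal, $(J^*_{s,t},G^*_{s,t})$ has the same law as $(J_{s,t},G_{s,t})$.
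\end{proof}

\section{Approximate controllability}

The following is the saturation argument of Agrachev and Sarychev \cite{AS}, in the bilinear form used by Duca and Nersesyan \cite{DN}.

\begin{lemma}\label{lem:control}
Let $a>0$ and let $\Zc$ generate $\Z$. For $t>0$ and strictly positive $\phi_0\in H^{7/5}$, the law of $\phi_t$ charges every $C^1$ neighborhood of every smooth positive function $\phi_1$.
\end{lemma}

\begin{proof}
By the Markov property we may take $\phi_0$ smooth. By \eqref{eq:psiV}, the solution depends continuously on the path $V$. The support of $V$ contains all piecewise smooth paths that start at zero and take values in the span of finitely many modes in $\Zc\cup\{0\}$. It therefore suffices to steer $\partial_t\phi=\phi''+\dot V\phi$ with such paths; the constant $\kappa$ is absorbed by the zero mode.

Let $\mathcal H$ be the set of smooth real $h$ such that, from every smooth $\phi$, one can steer arbitrarily close to $e^h\phi$ in $C^\infty$ in arbitrarily short time. This set is closed under sums, translations and limits. Using fast kicks, it contains all real trigonometric polynomials with frequencies in $\Zc\cup\{0\}$. Let $\mathcal H_0$ be the linear space of trigonometric polynomials $h$ with $\R h\subset\mathcal H$.

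For $h\in\mathcal H_0$, the operator $e^{-h/\sqrt\varepsilon}e^{-\varepsilon A}e^{h/\sqrt\varepsilon}$ is the time one flow of
\[
 \varepsilon\partial_{xx}+\sqrt\varepsilon\,(2h'\partial_x+h'')+h'^2 .
\]
By energy estimates, it converges on smooth functions to multiplication by $e^{h'^2}$ as $\varepsilon\to0$. So all positive multiples of $h'^2$ lie in $\mathcal H$. The sum of sufficiently many equally spaced translates of $h'^2$ is constant, so the negative multiples lie in $\mathcal H$ too.

By polarization, $\mathcal H_0$ is closed under $(h_1,h_2)\mapsto h_1'h_2'$. It is translation invariant, so its frequencies form a group containing $\Zc$. Hence $\mathcal H$ contains every smooth real function.

To arrive at the prescribed time, first choose a short control taking $1$ close to $\phi_1$. Then choose a short control taking $\phi_0$ sufficiently close to $1$, and run the heat flow between the two.
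\end{proof}

\end{document}
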